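\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\Sbar}{{\overline S}}
\newcommand{\OO}{\mathcal O}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\calN}{\mathcal N}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calW}{\mathcal W}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
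\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Res}{Res}
\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{A local Mumford--Tate theorem for K3 surfaces and Kuga--Satake varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a K3 surface over a number field $K$ whose transcendental Hodge structure has only scalar endomorphisms. We prove that a single decomposition group detects its Mumford--Tate group. More precisely, let $v\mid p$ be an ordinary place at which Frobenius generates a maximal torus. Then every class in the $p$-adic cohomology of a power of $X$ that is a Tate class over the local field $K_v$ is a linear combination of Hodge classes. In particular, the transcendental Galois representation is locally indecomposable at $v$, and Tate's conjecture on endomorphisms holds over $K_v$ for the Kuga--Satake variety. After a finite extension of $K$, these places have density $1$. The proof is a transcendence argument on a Shimura variety over a totally real field.
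\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a K3 surface over a number field $K\subseteq\Qbar\subseteq\CC$. Let $T$ be the orthogonal complement of the divisor classes in $H^2(X(\CC),\QQ(1))$. It is a polarized Hodge structure of weight $0$ with $h^{1,-1}=1$, and we denote its dimension by $d$. We assume throughout that the only endomorphisms of the Hodge structure $T$ are the scalars. Then $d\geq 3$, and the Mumford--Tate group of $T$ is $\SO(T)$ by a theorem of Zarhin \cite{Zar}.

Let $A$ be the Kuga--Satake variety of $X$, so that $T\subseteq\End(H^1(A(\CC),\QQ))$. After a finite extension of $K$, we may assume that $A$ is defined over $K$, that its $\ell$-adic monodromy groups are connected, and that this inclusion is Galois equivariant on $\ell$-adic cohomology \cite{Del72,And}. The action of $\Gal_K$ on $T_\ell:=T\otimes\QQ_\ell$ is then a representation
\[
\rho_\ell\colon \Gal_K\to \SO(T)(\QQ_\ell).
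\]

The image of $\rho_\ell$ is open, by work of Tankeev \cite{Tan} and Andr\'e \cite{And}. Zywina's effective open image theorem \cite[Theorem~1.2]{Zyw} bounds the index of the $\ell$-adic image of $A$ once $\ell$ exceeds a threshold. The threshold depends on an auxiliary place $v$ at which Frobenius generates a maximal torus. In such arguments the place $v$ supplies only the torus. The rest of the group comes from Faltings' theorem on endomorphisms, or from its effective form, and this is a statement about all of $\Gal_K$.

It is natural to ask how much of the group can be seen at $v$ alone. For $v\nmid\ell$, one sees the torus and nothing more. We will show that when $\ell$ is the residue characteristic of $v$, the decomposition group at $v$ already has the same invariants as the Mumford--Tate group.

\subsection{Some definitions}

Let $v$ be a finite place of $K$ at which $X$ has good reduction, and let $p$ be its residue characteristic. For $\ell\neq p$, the eigenvalues of Frobenius on $T_\ell$ are algebraic numbers that do not depend on $\ell$. The multiplicative group $\Phi_v$ that they generate has rank at most $\lfloor d/2\rfloor$.

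\begin{definition}
The place $v$ is \defi{generic} if $\Phi_v$ has rank $\lfloor d/2\rfloor$. It is \defi{ordinary} if the reduction of $X$ at $v$ is an ordinary K3 surface.
\end{definition}

We fix an embedding $\Qbar\subseteq\CC_p$ that induces $v$, and use it to view $\Gal_{K_v}$ as a subgroup of $\Gal_K$.

\subsection{Main results}

\begin{thm}\label{T:main}
Let $v\mid p$ be a generic ordinary place of $K$, and let $L$ be a finite extension of $K_v$.
\begin{enumerate}
\item[(a)] For every $m\geq 0$, each element of $T_p^{\otimes m}$ fixed by $\Gal_L$ is a $\QQ_p$-linear combination of Hodge classes.
\item[(b)] No proper reductive subgroup of $\SO(T)_{\QQ_p}$ contains $\rho_p(\Gal_L)$.
\item[(c)] We have $\End_{\Gal_L}(T_p)=\QQ_p$. In particular, $\rho_p|_{\Gal_L}$ is absolutely indecomposable.
\item[(d)] The natural map $\End(A)\otimes\ZZ_p\to\End_{\Gal_L}(\varprojlim_j A[p^j])$ is an isomorphism.
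\end{enumerate}
\end{thm}

There is no restriction on $p$, or on the ramification of $K$ at $v$.

\begin{cor}\label{C:density}
After replacing $K$ by a finite extension, the following hold for a set of places $v$ of density $1$, where $p$ is the residue characteristic of $v$.
\begin{enumerate}
\item[(a)] For all $i$ and $m$, the classes in $H^{2i}(X^m_\Qbar,\QQ_p(i))$ fixed by $\Gal_{K_v}$ are exactly those fixed by $\Gal_K$.
\item[(b)] The classes in $H^{2i}((X\times X)_\Qbar,\QQ_p(i))$ fixed by $\Gal_{K_v}$ are spanned by algebraic cycles.
\end{enumerate}
\end{cor}

\begin{remark}
The closest earlier results concern representations of dimension $2$. By Serre--Tate theory, the $p$-adic representation of an elliptic curve without complex multiplication does not split at an ordinary place above $p$, cf.~\cite[IV, A.2.4]{Ser}. Hida \cite{Hid} and Zhao \cite{Zha} proved the analogue for abelian varieties with real multiplication. This is the weight $2$ case of a question of Coleman and Greenberg, for which see \cite{CW}. Theorem~\ref{T:main}(c) answers the corresponding question for our K3 surfaces, where the dimension can be as large as $21$.

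The difficulty is that a local splitting is given by a polynomial in Frobenius whose coefficients are algebraic but need not be rational. Deformation theory alone cannot exclude it. One has to use that $X$ is defined over a number field.
\end{remark}

\begin{remark}
Tate's conjecture is false over $p$-adic fields in general \cite{LT,GL}, and our hypotheses cannot simply be dropped.

Take two geometrically non-isogenous elliptic curves over $\QQ$ without complex multiplication that have the same ordinary reduction at an odd prime $p$. Their rational Tate modules are isomorphic over $\QQ_p$. So (a) fails for the associated Kummer surface at this ordinary, non-generic, place.

Next suppose that $T$ had real multiplication by a field other than $\QQ$, that $p$ splits completely in this field, and that $K_v=\QQ_p$. Then $T_p$ would have an unramified summand at $v$, whose Frobenius endomorphism is in general not a combination of Hodge classes.
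\end{remark}

We deduce Theorem~\ref{T:main} from a transcendence theorem that holds at every ordinary place. In its statement, $T_D$ is the de Rham realization of $T$ over $\CC_p$ and $\pi$ is the linear crystalline Frobenius acting on it, see \S\ref{SS:real}.

\begin{thm}\label{T:trans}
Let $A$ be an abelian variety over a number field, with good ordinary reduction at a place $v\mid p$. Let $T\subseteq\End(H^1(A(\CC),\QQ))$ be a Hodge substructure of dimension $d\geq3$ with $h^{1,-1}=1$ and Mumford--Tate group $\SO(T)$. Let $R$ be a polynomial whose coefficients are totally real algebraic numbers. If $R(\pi)$ preserves the Hodge filtration of $T_D$, then $R(\pi)$ is a scalar.
\end{thm}

\begin{remark}
For any abelian variety, the analogue of Theorem~\ref{T:main}(a) at one place would imply the Mumford--Tate conjecture. We do not obtain new cases of that conjecture, since our method depends on the lines in a quadric. We also do not determine the Zariski closure of $\rho_p(\Gal_{K_v})$, which is a solvable group. We determine the smallest reductive group that contains it.
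\end{remark}

\subsection{Notation}

We write $f\ll g$ if $|f|\leq Cg$ for a constant $C$. In \S\S\ref{S:geometry}--\ref{S:trans}, the constants may depend on all of the fixed geometric data, but never on the parameters $a$, $b$, $k$, $J$ and $\nu$. A \defi{foliation} on a smooth variety is an algebraic subbundle of the tangent bundle that is closed under brackets. For a foliation $\calG$ and an ideal sheaf $\calI$, we denote by $\calG^j\calI$ the ideal generated by the derivatives of order at most $j$ along $\calG$ of the sections of $\calI$. The ideal of a section $f$ of a line bundle is denoted by $(f)$.

\subsection{Overview}

In \S\ref{S:background}, we use isogenies to move $A$ close to the canonical lift of its reduction.

In \S\ref{S:geometry}, we add a plane of Hodge classes to $T$ and extend scalars to a totally real field $F$. The resulting Shimura variety $S$ is locally a product $\calD_1\times\calD'$, where $\calD_1$ belongs to the inclusion $F\subseteq\Qbar$. The extra plane provides a line in $\calD_1$ through the point defined by $T$. As a formal curve in $S$, this line is defined over $\Qbar$ and is Zariski dense.

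A counterexample to Theorem~\ref{T:trans} gives a proper special subvariety $Y$, locally of the form $Y_1\times Y'$, such that the line lies $p$-adically in $Y_1$. We use modular forms whose weight is much larger along $\calD'$ than along $\calD_1$. Derivatives along $\calD'$ do not increase the small weight. So relatively few linear conditions suffice to make such a form very small on $Y_1\times\calD'$. In \S\ref{S:small}, we construct enough forms of controlled size, and in \S\ref{S:zero} we prove a zero estimate for them. In \S\ref{S:trans}, the product formula gives a contradiction. Theorem~\ref{T:main} and Corollary~\ref{C:density} are deduced in \S\ref{S:end}.

Several ingredients adapt known ideas. Estimating Taylor coefficients along the leaves of a foliation follows the Chudnovskys, Andr\'e and Bost, cf.~\cite{Bos}. The zero estimate combines the proof of Faltings' product theorem \cite{Fal} with the chains of ideals used by Nesterenko and by Brownawell and Masser \cite{BM}. The forms of \S\ref{S:small} come from classical theta series with harmonic coefficients \cite{Fre}. Lemma~\ref{L:approx} is in the spirit of Noot's work on canonical lifts \cite{Noo}.

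\section{Background: Hodge classes and ordinary reduction}\label{S:background}

In \S\S\ref{S:background}--\ref{S:trans}, let $A$, $T$ and $v$ be as in Theorem~\ref{T:trans}. We enlarge the base field $K$ whenever it is convenient.

\subsection{Realizations}\label{SS:real}

Normalize the quadratic form on $T$ to have signature $(d-2,2)$. This form and a projector onto $T$ are Hodge classes on a power of $A$. They are absolute Hodge classes by Deligne's theorem \cite{Del82}, so they have $\ell$-adic components and a de Rham component over $\Qbar$. Blasius \cite{Bla} showed that these components correspond under the $p$-adic comparison isomorphism and are fixed by crystalline Frobenius.

Let $A_v$ be the reduction of $A$ and set $D:=H^1_{\mathrm{cris}}(A_v)\otimes\CC_p$. The de Rham cohomology over $\CC_p$ of any lift of $A_v$ is identified with $D$. For two sufficiently close lifts in a family, the resulting isomorphism is parallel transport for the Gauss--Manin connection \cite{BO}.

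The de Rham realization of $T$ thus gives a quadratic space $T_D\subseteq\End(D)$. Its Hodge filtration is
\[
0\subseteq\omega\subseteq\omega^\perp\subseteq T_D
\]
for an isotropic line $\omega=\Fil^1$. Conjugation by the Frobenius endomorphism of $A_v$ induces a semisimple isometry $\pi$ of $T_D$. Its eigenvalues $\chi$ are quotients of Weil numbers. So they lie in a CM field and satisfy $\bar\chi=\chi^{-1}$.

Since $A_v$ is ordinary, the Hodge and slope filtrations of $D$ are opposite. The same is true on the direct summand $T_D$ of $\End(D)$. So $\pi$ has slopes $1,0,-1$ with multiplicities $1,d-2,1$, and $\omega$ has a non-zero component of slope $1$.

\subsection{Approaching the canonical lift}

Let $G$ be the Mumford--Tate group of $A$. A Shimura variety of Hodge type for $G$ carries a variation of Hodge structure $\TT$ attached to $T$. Its de Rham bundle $\calT$ is defined over $\Qbar$.

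\begin{lemma}\label{L:approx}
There is a connected component $\calS$ of a Shimura variety for $G$ of neat level, and there are points $P_0,P_1,\ldots\in\calS(\Qbar)$, with the following properties.
\begin{enumerate}
\item[(i)] The points $P_j$ converge $p$-adically to $P_0$, and $\TT_{P_j}\cong T$ as Hodge structures for $j\geq1$.
\item[(ii)] There is an isometry $\calT_{P_0}\otimes\CC_p\cong T_D$ under which $\pi$ is the de Rham component of an automorphism of the Hodge structure $\TT_{P_0}$.
\item[(iii)] For $j$ large, parallel transport from $P_j$ to $P_0$ takes the Hodge line to $\pi^{-k_j}\omega$ for some integer $k_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Enlarging $K$ replaces Frobenius by a power, but we keep the name $\pi$ for the original operator. We may assume that $\Gal_K$ acts on the rational Tate module $V_p$ through $G(\QQ_p)$.

Let $V'\subseteq V_p$ come from the connected part of the $p$-divisible group at $v$. Inertia acts on $V'$ by the cyclotomic character and acts trivially on $V_p/V'$. Take an element of inertia whose cyclotomic character has infinite order. The Zariski closure of the group it generates is the image of a cocharacter $\mu$ of $G_{\QQ_p}$, which has weight $1$ on $V'$ and weight $0$ on a complement $V''$. After an isogeny and an extension of $K$, the Tate module of $A$ is the sum of its intersections with $V'$ and $V''$. Fix a polarization, and a level structure over $K$ of level at least $3$ and prime to $p$.

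Let $q$ be the cardinality of the residue field. Let $A_j$ be the quotient of $A$ by the connected part of $A[q^j]$. It is the Hecke translate of $A$ by $\mu(q^{-j})$. So it is the fiber at a $\Qbar$-point $P_j$ of the Shimura variety of $G$, and the isogeny $A\to A_j$ identifies $\TT_{P_j}$ with $T$. This isogeny reduces to the $q^j$-power Frobenius of $A_v$. Hence $A_j$, with its polarization and level structure, is again a lift of $A_v$.

By \cite[Theorem~2.1]{Kat}, the Serre--Tate pairing of $A_j$ is the $q^j$-th power of that of $A$, up to automorphisms of the two \'etale Tate modules. These pairings tend to $1$. So $A_j$ converges in the Siegel moduli space to the canonical lift $A_0$ of $A_v$, which has complex multiplication and is defined over $\Qbar$. The Shimura variety of $G$ is finite over the Siegel space. After passing to a subsequence, the $P_j$ therefore converge to a $\Qbar$-point $P_0$ with fiber $A_0$, and lie on the component $\calS$ containing it. This proves (i).

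Identify the de Rham cohomology of each $A_j$ with $D$. Pullback by $A\to A_j$ then acts on $\End(D)$ by a power of Frobenius. So for $j\geq1$ we have $\calT_{P_j}\otimes\CC_p=T_D$, with the same quadratic form and with Hodge line $\pi^{-k_j}\omega$. Since $\calT$ and its form are horizontal, we also have $\calT_{P_0}\otimes\CC_p=T_D$. This proves (iii).

Finally, every endomorphism of $A_v$ lifts to $A_0$. Conjugation by the lift of the original Frobenius preserves $\calT_{P_0}$, and hence preserves $\TT_{P_0}$. This proves (ii).
\end{proof}

\section{Some geometry of orthogonal Shimura varieties}\label{S:geometry}

\subsection{The variety $S$}\label{SS:S}

Fix a totally real field $F\subseteq\Qbar$ of degree $r\geq2$. Regard $\QQ(i)$ as a positive definite plane, using its norm form, and set
\[
W_0:=T\oplus\QQ(i),\qquad W:=W_0\otimes F,\qquad \mathbf G:=\Res_{F/\QQ}\Spin(W).
\]
Fix a component of the period domain of $W_0$. It is open in the $d$-dimensional quadric of isotropic lines in $W_0\otimes\CC$. The symmetric domain of $\mathbf G$ is a product $\calD=\prod_\sigma\calD_\sigma$ of copies of this component, indexed by the embeddings $\sigma\colon F\to\Qbar$. We use the index $1$ for the inclusion and write
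\[
\calD=\calD_1\times\calD',\qquad n:=\dim\calD'=(r-1)d.
\]
Let $S:=\Gamma\backslash\calD$ for a sufficiently small neat congruence subgroup $\Gamma\subseteq\mathbf G(\QQ)$.

Let $H$ be the Clifford algebra of $W$, with the trace from $F$ to $\QQ$ of a Kuga--Satake symplectic form, cf.~\cite[\S3]{MP}. We may assume that $\Gamma$ preserves a self-dual lattice in $H$. We obtain a principally polarized abelian scheme over $S$, of relative dimension $g$ say. Let $\EE$ be its Hodge bundle. The representations $W$ and $\so(W)$ of $\mathbf G$ are direct summands of $\End(H)$.

The variety $S$ and this abelian scheme are defined over $\Qbar$. By Deligne's theorem, so is the filtered flat bundle $\calW=\bigoplus_\sigma\calW_\sigma$ attached to $W$. Set $\lambda_\sigma:=\Fil^1\calW_\sigma$. The tangent bundle of $S$ is the direct sum of the foliations $\calF_\sigma=\lambda_\sigma^{-1}\otimes(\lambda_\sigma^\perp/\lambda_\sigma)$. Define
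\[
\calF:={\bigoplus}_{\sigma\neq1}\calF_\sigma,\qquad \lambda:={\bigotimes}_{\sigma\neq1}\lambda_\sigma .
\]
So $\calF_1$ is tangent to $\calD_1$ and $\calF$ is tangent to $\calD'$.

The step $\Fil^1$ of the bundle attached to $\End(H)$ is $\EE^{\otimes2}$. The steps $\Fil^1$ for the $\sigma$-components of $W$ and $\so(W)$ are $\lambda_\sigma$ and $\calF_\sigma^\vee\cong\calF_\sigma\otimes\lambda_\sigma^2$. These two bundles are thus direct summands of $\EE^{\otimes2}$. In particular, with $s:=2(r-1)$, there is a surjective map of automorphic vector bundles
\begin{equation}\label{E:Q}
Q\colon\EE^{\otimes s}\to\lambda
\end{equation}
defined over $\Qbar$.

Let $\Sbar$ be a smooth projective toroidal compactification of $S$ over $\Qbar$ that maps to a toroidal compactification of the Siegel space $\calA_g$. We keep the same names for the canonical extensions of our bundles. The extension of the tangent bundle is the logarithmic tangent bundle \cite[\S3]{Mum}.

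\begin{lemma}\label{L:nef}
\hfill
\begin{enumerate}
\item[(i)] The bundles $\lambda$ and $\calF\otimes\lambda^2$ are nef on $\Sbar$.
\item[(ii)] Let $Z$ be an irreducible projective variety with an ample line bundle $M$, and with a morphism to $\Sbar$ whose image meets $S$. Let $e(Z)$ be the generic rank of the locally defined projection from $Z$ to $\calD'$. Then $\lambda^e\cdot M^{\dim Z-e}$ is a positive integer for $0\leq e\leq e(Z)$, and is zero for $e(Z)<e\leq\dim Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bundle $\EE$ is nef by the Fujita--Kawamata theorem \cite{Kaw}, so the direct summands of $\EE^{\otimes2}$ are nef. This gives (i).

The invariant metric on $\lambda$ is good in the sense of \cite{Mum}, and it remains good on a log resolution of $Z$. By \cite[Theorem~1.4]{Mum}, the intersection number in (ii) is the integral of $c_1(\lambda)^e\wedge c_1(M)^{\dim Z-e}$. Here we use the invariant form for $\lambda$ and a K\"ahler form for $M$. The form $c_1(\lambda)$ is the pullback of a K\"ahler form on $\calD'$, and (ii) follows.
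\end{proof}

\subsection{Isotropic lines}\label{SS:lines}

Let $S^\sharp\to S$ be the bundle of totally isotropic planes $\Pi\subseteq\calW_1$ that contain $\lambda_1$. It is a bundle of smooth quadrics of dimension $d-2\geq1$, and it extends to such a bundle $\Sbar^\sharp\to\Sbar$. Set $\delta:=\dim S^\sharp$, and let $\Theta$ be the tangent bundle of $S^\sharp$.

Locally, $S^\sharp$ is a product $\calD_1^\sharp\times\calD'$. We again write $\calF$ for the foliation tangent to $\calD'$. Let $\calN$ be the foliation of rank $1$ along which $\Pi$ and the lines $\lambda_\sigma$ with $\sigma\neq1$ are horizontal. Along a leaf of $\calN$, the point of $\calD_1$ moves in the projective line $\PP(\Pi)$. Both foliations are defined over $\Qbar$, since they are defined by the connection. The foliation $\calN$ is pulled back from $\calD_1^\sharp$. So $S^\sharp$ has local analytic coordinates
\begin{equation}\label{E:coords}
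(t,z,u)\qquad\text{with}\qquad \calN=\langle\partial_t\rangle\quad\text{and}\quad\calF=\langle\partial_{z_1},\ldots,\partial_{z_n}\rangle,
\end{equation}
where $(t,u)$ are coordinates on $\calD_1^\sharp$ and $z$ are coordinates on $\calD'$.

Call $x\in S(\Qbar)$ a \defi{generic diagonal point} if it comes from a point of the diagonal of $\calD$ at which the plane $\QQ(i)$ consists of Hodge classes and $T$ has Mumford--Tate group $\SO(T)$. Fix a non-zero vector $\eta\in\QQ(i)\otimes\Qbar$ on which $\QQ(i)$ acts through its inclusion in $\Qbar$. This vector is isotropic, and it lies in the $\Qbar$-vector space $\calW_{1,x}$. The plane $\lambda_{1,x}\oplus\Qbar\eta$ thus defines a point $x^\sharp\in S^\sharp(\Qbar)$.

\begin{lemma}\label{L:dense}
For a generic diagonal point $x$, the germ at $x^\sharp$ of the leaf of $\calN$ has Zariski dense image in $S$.
\end{lemma}
\begin{proof}
The leaf comes from an algebraic curve in the compact dual of $\calD$. By the Ax--Lindemann theorem \cite{KUY}, the Zariski closure of its image is weakly special. So it comes from the orbit of a connected subgroup $\mathbf M\subseteq\mathbf G$ that is defined over $\QQ$ and normalized by the Mumford--Tate group of $x$, cf.~\cite[\S4]{Moo}.

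The Lie algebra $\mathfrak m$ of $\mathbf M$ is a Hodge substructure of $\so(W)$, and $\mathfrak m^{-1,1}$ is the tangent space of the orbit. Identify each factor of $\so(W)\otimes\CC$ with $\bigwedge^2(W_0\otimes\CC)$. The tangent line of our curve is $T^{-1,1}\wedge\eta$ in the first factor. Since $\mathfrak m_\CC$ is stable under $\SO(T)$ and under complex conjugation, it contains $T_\CC\wedge\eta$ and $T_\CC\wedge\bar\eta$ in that factor. These subspaces generate the factor as a Lie algebra. Since $\mathfrak m$ is defined over $\QQ$, it contains all the other factors as well. So $\mathbf M=\mathbf G$.
\end{proof}

\subsection{Differential operators}

The first part of the next lemma is where the product structure is used. It says that the cost of differentiating many times along $\calF$ can be paid with $\lambda$ alone.

\begin{lemma}\label{L:ops}
The following hold for all sufficiently high powers $\calH$ and $\calH^\sharp$ of fixed ample line bundles on $\Sbar$ and $\Sbar^\sharp$, respectively.
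\begin{enumerate}
\item[(i)] For every line bundle $M$ on $\Sbar$ and every $j\geq0$, the differential operators along $\calF$ of order at most $j$ from $M$ to $M\otimes\lambda^{2j}\otimes\calH$ are generated over $S$ by operators defined on all of $\Sbar$.
\item[(ii)] The same is true for operators $M\to M\otimes\calH$ of order at most $1$ along $\calF_1$. On $\Sbar^\sharp$, it is true for operators $M\to M\otimes\calH^\sharp$ of order at most $1$ along $\calN$, and along $\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bundle $\calF$ on $\Sbar$ is a direct summand of the logarithmic tangent bundle and is closed under brackets. Set $\mathcal E:=\calF\otimes\lambda^2$. The operators in (i) thus extend to a sheaf on $\Sbar$ that has a filtration with graded pieces
\[
\Sym^{i}\mathcal E\otimes\lambda^{2(j-i)}\otimes\calH,\qquad 0\leq i\leq j.
\]
Since $\mathcal E$ is nef, Griffiths' vanishing theorem \cite[\S7.3]{Laz} shows that $K_\Sbar\otimes\det\mathcal E\otimes\Sym^i\mathcal E\otimes B$ has no higher cohomology for any ample $B$. So for $\calH$ large, independently of $i$, $j$ and $M$, the graded pieces are $0$-regular with respect to a fixed very ample bundle. The sheaf itself is then $0$-regular, and hence globally generated.

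For (ii), extend the foliation to a coherent sheaf $\calG$ of vector fields on the compactification. The operators $M\to M$ of order at most $1$ along $\calG$ form an extension of $\calG$ by $\OO$. Both terms are $0$-regular after a sufficiently ample twist.
\end{proof}

We fix such bundles over $\Qbar$. We also require that $\calH\otimes M$ is very ample for every nef line bundle $M$, that $\calH_1:=\calH\otimes(\det\EE)^{-s}$ is very ample, and that $\calH^\sharp\otimes\calH^{-1}$ is ample. For a large integer $a$, define
\begin{equation}\label{E:params}
b:=a^{(\delta+1)^\delta},\qquad L_a:=\calH^a\otimes\lambda^b,\qquad\kappa:=2\delta+2 .
\end{equation}

\begin{prop}\label{P:count}
Let $Y\subseteq S$ be an irreducible closed subvariety. Suppose that near a general point, $Y$ is a product $Y_1\times Y'\subseteq\calD_1\times\calD'$ with $\dim Y_1<d$. Then for all integers $J\geq b$ and $\nu\geq1$, the subspace
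\[
\{f\in H^0(\Sbar,L_a^\nu):\ \calF_1^{\kappa\nu}\calF^{J\nu}(f)\text{ vanishes on }Y\}
\]
has codimension $\ll a^{d-1}J^n\nu^{n+d}$.
\end{prop}
\begin{proof}
Set $d_1:=\dim Y_1$ and $e:=\dim Y'$. Let $N_1$ and $N'$ be the normal spaces of $Y_1$ and $Y'$ at a general point of $Y$. We impose the vanishing of $\calF_1^h\calF^j(f)$ on $Y$, for $h\leq\kappa\nu$ and $j\leq J\nu$, by induction on $h+j$.

Suppose that it is known for $(h-1,j)$ and $(h,j-1)$, where a pair with a negative entry imposes no condition. Let $D_1$ and $D_2$ be operators of orders $h$ and $j$ along $\calF_1$ and $\calF$. In product coordinates adapted to $Y$, we see that $D_1D_2f|_Y$ depends only on the image of the symbol in $\Sym^hN_1\otimes\Sym^jN'$. By Lemma~\ref{L:ops}, we can choose global operators $D_1D_2$ whose symbols give a basis of this space. It suffices to impose $D_1D_2f|_Y=0$ for these operators. In total, we use $\ll\nu^{d-d_1}(J\nu)^{n-e}$ operators.

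Each $D_1D_2f$ is a section of the very ample bundle $\calH^{a\nu+h+1}\otimes\lambda^{b\nu+2j}$. By Lemma~\ref{L:nef}(ii), the closure $\overline Y$ has degree $\ll(a\nu)^{d_1}(J\nu)^e$ for this bundle. The dimension of the space of sections on $\overline Y$ is at most this degree plus $\dim Y$. Multiplying the two bounds gives $a^{d_1}J^n\nu^{n+d}$, and $d_1\leq d-1$.
\end{proof}

\section{Modular forms of small size}\label{S:small}

Fix $x\in S(\Qbar)$, and an affine open neighborhood $U\subseteq S$ of $x$ with trivializations of $\EE$, $\lambda$ and $\calH_1$. Sections of our line bundles then become functions on $U$. Enlarge $K$ so that all of this is defined over $K$.

Choose a finite set $\Sigma$ of places of $K$ that contains the archimedean ones. We take it so large that $U$ has a smooth affine model $\mathcal U$ over the $\Sigma$-integers to which the following extend: the point $x$, the map to $\calA_g$, the trivializations, the map $Q$, and a basis of $H^0(\Sbar,\calH_1)$. For each $w\in\Sigma$, fix a closed polydisc $U_w\subseteq U(\CC_w)$ that is a neighborhood of $x$. We say that a section $f$ has \defi{size at most $B$} if $f\in\OO(\mathcal U)$ and $|f|_w\leq e^B$ on $U_w$ for all $w\in\Sigma$.

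\begin{prop}\label{P:small}
Suppose that $a$ is sufficiently large. Then for infinitely many $\nu$, there are $\gg a^db^n\nu^{n+d}$ linearly independent elements of $H^0(\Sbar,L_a^\nu)$ of size $\ll\nu b\log b$.
\end{prop}

The rest of the section proves this proposition. Set $k:=b/a$ and $N:=2k$.

\subsection{Theta series}

For $\tau$ in the Siegel half space, trivialize the Hodge bundle of $\CC^g/(\ZZ^g+\tau\ZZ^g)$ by the forms $2\pi i\,du_j$. In this section $\pi$ is the real number, and $\mathbf e(y):=\exp(2\pi iy)$. For a characteristic $m=(\alpha,\beta)\in N^{-1}\ZZ^{2g}$ with entries in $[0,1)$, let
\[
\theta_m(\tau,u):=\sum_{y\in\ZZ^g+\alpha}\mathbf e\big(\tfrac12\,{}^ty\tau y+{}^ty(u+\beta)\big).
\]
Take a second characteristic $m'=(\alpha',\beta')$. The term of degree $k$ in $u$ of $\theta_m(\tau,u)\,\theta_{m'}(\tau,iu)$ is $1/k!$ times the tensor
\[
\theta_{m,m'}(\tau):=\sum_{y\in\ZZ^g+\alpha}\ \sum_{y'\in\ZZ^g+\alpha'}(y+iy')^{\otimes k}\,\mathbf e\big(\tfrac12\,{}^ty\tau y+\tfrac12\,{}^ty'\tau y'+{}^ty\beta+{}^ty'\beta'\big).
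\]
The transformation law of $\theta_m$ under $\Sp_{2g}(\ZZ)$ involves the exponential of a quadratic form in $u$ that does not depend on $m$ \cite[II.5]{Igu}. The factors for $u$ and $iu$ cancel. So $\Sp_{2g}(\ZZ)$ permutes the $\theta_{m,m'}$ up to roots of unity, when they are viewed as sections of $\EE^{\otimes k}\otimes\det\EE$. Note that the power of $\det\EE$ does not grow with $k$.

Let $\mathscr T$ be the family of the $N^{4gs}$ products
\[
\vartheta=N^{ks}\,\theta_{m_1,m_1'}\otimes\cdots\otimes\theta_{m_s,m_s'}.
\]
They are sections over the half space of $\mathcal V:=\EE^{\otimes ks}\otimes(\det\EE)^s$, and their Fourier coefficients are cyclotomic integers. Galois conjugation of the coefficients also permutes $\mathscr T$ up to roots of unity. Indeed, it multiplies $\beta$ and $\beta'$ by an integer prime to $N$, and the change $i\mapsto-i$ is undone by $y'\mapsto-y'$.

So there is an integer $e_0\geq1$ such that the $j$-th elementary symmetric function of the $\vartheta^{e_0}$ is a modular form of level $1$, with values in $\Sym^{je_0}\mathcal V$ and with Fourier coefficients in $\ZZ$. By the $q$-expansion and Koecher principles, it is a section over the toroidal compactification of $\calA_g$ over $\ZZ$, cf.~\cite[V.1]{FC} and \cite{Ich}.

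The map (\ref{E:Q}) gives a linear map $Q^k$ from $\mathcal V$ to $M:=\lambda^k\otimes(\det\EE)^s$, which satisfies
\[
Q^k(\xi_1^{\otimes k}\otimes\cdots\otimes\xi_s^{\otimes k})=Q(\xi_1,\ldots,\xi_s)^k.
\]
Apply it to the elementary symmetric functions, and raise the results to a common degree $E$. We obtain sections $\phi_j\in H^0(\Sbar,M^E)$ for $1\leq j\leq|\mathscr T|$. The usual comparison between the roots and the coefficients of a monic polynomial gives
\begin{equation}\label{E:psi}
\psi_k:=\frac1E\log\max_j|\phi_j|=\log\max_{\vartheta\in\mathscr T}|Q^k(\vartheta)|+O(\log k)
\end{equation}
in any local trivialization.

\begin{lemma}\label{L:size}
The sections $\phi_j$ have size $\ll Ek\log k$.
\end{lemma}
\begin{proof}
They lie in $\OO(\mathcal U)$ by our choice of $\Sigma$.

Let $w\in\Sigma$ be finite. The compactification of $\calA_g$ over $\ZZ$ is proper, so it gives a norm on $\EE$. On $U_w$, this norm is comparable with the one given by our trivialization. The symmetric functions have norm at most $1$ and $Q$ is bounded. So $\log|\phi_j|_w\leq O(Ek)$ on $U_w$.

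Let $w$ be archimedean. The symmetric functions are defined over $\ZZ$, so they are given at $w$ by the same series. On a compact subset of the half space, these series satisfy $\log|Q^k(\vartheta)|\leq O(k\log k)$.
\end{proof}

\begin{lemma}\label{L:limit}
Let $\Omega$ be a small ball in $S(\CC)$. There are constants $C_k$ such that $\psi_k/k-C_k$ converges uniformly on $\Omega$, as $k\to\infty$, to a potential for the invariant form $c_1(\lambda)$.
\end{lemma}
\begin{proof}
Lift a neighborhood of $\overline\Omega$ to the half space, and trivialize $\lambda$ there. The function $N^{-ks}Q^k(\vartheta)$ is a sum over $\xi=(\xi_1,\ldots,\xi_s)$ in a translate of $\ZZ[i]^{gs}$. Its terms have absolute value
\[
|Q(\xi)|^k\exp(-\pi\|\xi\|^2),\qquad\text{where}\quad\|\xi\|^2:={\sum}_j{}^t\xi_j(\operatorname{Im}\tau)\bar\xi_j.
\]
Up to a constant, $\|\cdot\|$ is the Hodge norm. With $\xi=\sqrt k\,\zeta$, the absolute value is $k^{ks/2}\exp(k\,h(\zeta))$, where $h(\zeta):=\log|Q(\zeta)|-\pi\|\zeta\|^2$. Let $\Psi$ be the maximum of $h$. It is a function on $\Omega$.

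The terms with $|\xi|\geq k$ contribute $O(e^{-ck^2})$ in total, for some $c>0$. There are $k^{O(1)}$ other terms. Therefore
\[
\max_\vartheta|N^{-ks}Q^k(\vartheta)|\leq k^{ks/2}\exp(k\Psi+o(k)).
\]
For the reverse inequality, choose $\xi_0\in\ZZ[i]^{gs}$ at bounded distance from $\sqrt k\,\zeta_0$, where $\zeta_0$ maximizes $h$. Consider the $\vartheta$ for which all the $\alpha$ and $\alpha'$ are zero. By Fourier inversion in the $\beta$ and $\beta'$, the subseries over $\xi\equiv\xi_0\pmod N$ is an average of these series, each multiplied by a root of unity. For large $k$, every term of the subseries other than $\xi_0$ has $|\xi|\geq k$. This gives the same estimate from below.

By (\ref{E:psi}), the functions $\psi_k/k$ converge to $\Psi$ up to additive constants. The map $Q$ is equivariant and $\mathbf G(\RR)$ acts transitively on $\calD$. So, up to a constant, $-\Psi$ is the logarithm of the invariant norm of the trivializing section of $\lambda$.
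\end{proof}

\subsection{Proof of Proposition~\ref{P:small}}

Let $\widetilde S$ be the closure of the graph of the rational map on $\Sbar$ defined by the $\phi_j$. Let $\widetilde M$ be the pullback of $\OO(1)$ to $\widetilde S$. The function $E\psi_k$ is a local potential for a continuous semipositive metric on $\widetilde M$. Therefore
\[
E^{-n}\,\widetilde M^n\cdot\calH_1^d\ \geq\ \int_\Omega(dd^c\psi_k)^n\wedge c_1(\calH_1)^d\ \gg\ k^n
\]
for all large $k$. The second inequality follows from Lemma~\ref{L:limit} and the continuity of the Monge--Amp\`ere operator under uniform limits \cite{BT}, since $c_1(\lambda)^n\wedge c_1(\calH_1)^d$ is a volume form.

Let $\nu$ be a multiple of $E$. Multiply a monomial of degree $a\nu/E$ in the $\phi_j$ by a monomial of degree $a\nu$ in our basis of $H^0(\Sbar,\calH_1)$. The product is a section of $M^{a\nu}\otimes\calH_1^{a\nu}=L_a^\nu$. By Lemma~\ref{L:size}, it has size $\ll\nu b\log b$.

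These products span the piece of degree $\nu/E$ of the homogeneous coordinate ring of $\widetilde S$, for an embedding given by $\widetilde M^a\otimes\calH_1^{aE}$. For $\nu$ large, the dimension of this piece is
\[
\gg(a\nu)^{n+d}\,(E^{-1}\widetilde M+\calH_1)^{n+d}\gg(a\nu)^{n+d}k^n=a^db^n\nu^{n+d}.
\]
This proves the proposition.\qed

\section{A zero estimate}\label{S:zero}

\begin{prop}\label{P:zero}
Let $x$ be a generic diagonal point, and suppose that $a$ is sufficiently large. Then for every $\nu\geq1$ and every non-zero $f\in H^0(\Sbar,L_a^\nu)$, the ideal $\Theta^{\delta\nu}\calN^{b\nu}\calF^{\delta b\nu}(f)$ on $S^\sharp$ does not vanish at $x^\sharp$.
\end{prop}
\begin{proof}
We work over $\CC$. For $0\leq l\leq\delta$, set $a_l:=a^{(\delta+1)^l}$, so that $a_\delta=b$. Define the ideals
\[
\calI_l:=\Theta^{l\nu}\calN^{a_l\nu}\calF^{lb\nu}(f).
\]
They form an increasing chain and they contain $(f)$. Suppose that $\calI_\delta$ vanishes at $x^\sharp$. The $\delta+1$ zero loci then all pass through $x^\sharp$, and their dimensions there lie between $0$ and $\delta-1$. So for some $l<\delta$, the zero loci of $\calI_l$ and $\calI_{l+1}$ have a common irreducible component $Z$ that contains $x^\sharp$.

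Let $c$ be the codimension of $Z$, and let $\mu$ be the length of $\OO/\calI_l$ at its generic point. Let $T_Z$ and $N_Z$ be the tangent and normal spaces at a general point of $Z$. Define integers $c'$, $\epsilon\in\{0,1\}$ and $e$ by
\[
c':=\operatorname{rank}(\calF\to N_Z),\qquad c'+\epsilon:=\operatorname{rank}(\calF\oplus\calN\to N_Z),\qquad e:=\operatorname{rank}(T_Z\to\calF).
\]
The last map is the projection to $\calD'$. Its image contains $T_Z\cap\calF$, which has dimension $n-c'$. So $e\geq n-c'$.

We first bound $\mu$ from below. Use the coordinates (\ref{E:coords}) at a general point of $Z$. There is a coordinate slice of dimension $c$, transverse to $Z$, that uses $c'$ of the coordinates $z$ and that uses $t$ exactly when $\epsilon=1$. Near this point, $\OO/\calI_l$ is a successive extension of $\mu$ copies of $\OO_Z$. So the restriction of $\calI_l$ to the slice has colength at most $\mu$. On the other hand, we have $\partial_u^\beta\partial_t^i\partial_z^\gamma\calI_l\subseteq\calI_{l+1}$ whenever
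\[
|\beta|\leq\nu,\qquad i\leq(a_{l+1}-a_l)\nu,\qquad|\gamma|\leq b\nu,
\]
and $\calI_{l+1}$ vanishes on $Z$. Counting such derivatives in the coordinates of the slice gives
\begin{equation}\label{E:lower}
\mu\gg\nu^c\,b^{c'}a_{l+1}^{\epsilon}.
\end{equation}

We next bound $\mu$ from above. By Lemma~\ref{L:ops}, the ideal $\calI_l$ is generated on $S^\sharp$ by global sections of the nef bundle
\[
M:=L_a^\nu\otimes\lambda^{2lb\nu}\otimes\calH\otimes(\calH^\sharp)^{(a_l+l)\nu}.
\]
Intersect $\Sbar^\sharp$ successively with the divisors of $c$ general such sections, keeping at each step only the components that contain $Z$. Each intersection is proper, because $Z$ is a component of the zero locus of $\calI_l$. The final cycle is $\mu'\overline Z$ with $\mu'\geq\mu$. Discarding components cannot increase an intersection number with nef classes. So by Lemma~\ref{L:nef}(ii),
\[
\mu\leq\mu\,\big(\overline Z\cdot\lambda^e\cdot(\calH^\sharp)^{\delta-c-e}\big)\leq M^c\cdot\lambda^e\cdot(\calH^\sharp)^{\delta-c-e}.
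\]
There is a constant $C$ for which $C\nu(a_l\calH^\sharp+b\lambda)-M$ is nef. By Lemma~\ref{L:nef}(ii) for $\Sbar^\sharp$, every monomial in $\lambda$ and $\calH^\sharp$ with more than $n$ factors $\lambda$ has degree zero. Hence
\begin{equation}\label{E:upper}
\mu\ll\nu^c\,a_l^{\delta}\,b^{n-e}.
\end{equation}

Together, (\ref{E:lower}) and (\ref{E:upper}) give $b^{\,e-(n-c')}a_{l+1}^\epsilon\ll a_l^\delta$. We have $b\geq a_{l+1}=a_l^{\delta+1}$. For large $a$, this forces $e=n-c'$ and $\epsilon=0$.

Since $\epsilon=0$, there is a vector $y\in\calF$ with $\partial_t+y\in T_Z$. Its projection to $\calF$ is $y$. Since $e=n-c'$, this projection lies in $T_Z$. So $\partial_t\in T_Z$, and $Z$ is invariant under $\calN$. It therefore contains the germ of the leaf through $x^\sharp$. As $f$ vanishes on $Z$, Lemma~\ref{L:dense} gives $f=0$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{T:trans}}\label{S:trans}

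Suppose that $R(\pi)$ preserves the Hodge filtration of $T_D$ and is not a scalar.

\subsection{The special subvariety}

Both $R(\pi)$ and its adjoint $R(\pi^{-1})$ preserve $\omega$. Let $\chi$ be an eigenvalue of $\pi$ for which $\omega$ has a non-zero component, and set $c:=R(\chi)$. Then $R(\pi)$ acts on $\omega$ by $c$, and its adjoint acts by $R(\chi^{-1})=\bar c$. The number $c$ lies in a CM field. So we can choose a totally real field $F\neq\QQ$ that contains the coefficients of $R$ and satisfies $c\in F(i)$.

Take $\calS$ and the points $P_j$ from Lemma~\ref{L:approx}, and form the variety $S$ of \S\ref{SS:S} for this field $F$. After replacing $\calS$ by a finite \'etale cover, and lifting the $P_j$ to a convergent sequence, the variation $(\TT\oplus\QQ(i))\otimes F$ defines a period map $\calS\to S$. This map is algebraic by Borel's theorem. It is defined over $\Qbar$ because it takes special points to special points. By Deligne's theorem, the pullback of each $\calW_\sigma$ is identified over $\Qbar$ with $\calT\oplus(\QQ(i)\otimes\OO)$. Let $x_j\in S(\Qbar)$ be the image of $P_j$. For $j\geq1$, it is a generic diagonal point.

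Lift $P_0$ to the universal cover of $\calS(\CC)$. By Lemma~\ref{L:approx}(ii), we may then regard $\pi$ as a rational isometry of $T$ that is a Hodge class at this point. Define
\[
\phi:=R(\pi)\oplus c\ \in\ \End_F\big((T\otimes F)\oplus F(i)\big)=\End_F(W),
\]
where $c$ acts by multiplication. It is a Hodge class at the corresponding point of $\calD$ above $x_0$. Take the connected component, through this point, of the locus in $\calD$ where $\phi$ is a Hodge class. Its image $Y\subseteq S$ is a special subvariety, so it is algebraic and defined over $\Qbar$.

This component is a product over the embeddings $\sigma$. Its factor at $\sigma$ is open in the variety of isotropic lines in a joint eigenspace $W_\sigma'$ of $\phi$ and its adjoint. The eigenspace is non-degenerate if the eigenvalue is real, and is totally isotropic otherwise. In both cases, that variety is smooth. The space $W_1'$ belongs to the eigenvalues $(c,\bar c)$. It is a proper subspace because $R(\pi)$ is not a scalar. So $Y$ satisfies the hypothesis of Proposition~\ref{P:count}.

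\subsection{A $p$-adic neighborhood}

The formal period map at $x_0$ is defined over $\Qbar$. It identifies the completion of $S$ with a product of completions of quadrics, and it identifies the above branch of $Y$ with the product just described. It has a positive radius of convergence over $\CC_p$.

Choose an affine open neighborhood $U$ of $x_0$ on which $\EE$, $\lambda$ and $\calH_1$ are trivial. We obtain a closed unit polydisc
\[
\Delta=\Delta_1\times\Delta'\subseteq U(\CC_p)
\]
centered at $x_0$, with coordinates $(y,z)$, on which $\calW$ has a horizontal trivialization. Here $\Delta_1$ is a polydisc in the first quadric and $\calF$ is tangent to $\Delta'$. We choose the coordinates $y$ so that the isotropic lines in $W_1'$ form a coordinate subspace $Y_1\subseteq\Delta_1$. Then $Y_1\times\{0\}\subseteq Y$.

Fix $j$ so large that $x:=x_j$ lies in $p\Delta$ and that Lemma~\ref{L:approx}(iii) applies inside $\Delta$. In the horizontal trivialization, the plane that defines $x^\sharp$ is $\Pi=\pi^{-k_j}\omega\oplus\CC_p\eta$. Since $\pi$ commutes with $R(\pi)$ and $R(\pi^{-1})$, the first summand lies in $W'_1$. So does $\eta$, by the definition of $\phi$.

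Let $\mathscr L$ be the image in $S$ of the germ at $x^\sharp$ of the leaf of $\calN\oplus\calF$. It is a smooth formal subvariety of dimension $n+1$, defined over $\Qbar$. In $\Delta$, it is the germ at $x$ of $\PP(\Pi)\times\Delta'$. We have thus shown that
\begin{equation}\label{E:inside}
\mathscr L\subseteq Y_1\times\Delta'.
\end{equation}

Enlarge $K$ so that all of the algebraic objects above are defined over it. We use the notion of size from \S\ref{S:small}, with $v\in\Sigma$ and $U_v=\Delta$.

Choose \'etale coordinates $(t,u)=(t_0,\ldots,t_n,u_1,\ldots,u_{d-1})$ on $S$, defined over $K$ and centered at $x$, such that $\mathscr L$ is a graph $u=\varphi(t)$. Near $x^\sharp$, the foliation $\calN\oplus\calF$ has a basis of commuting algebraic vector fields $D_0,\ldots,D_n$ dual to $dt_0,\ldots,dt_n$. The coefficient of $t^\alpha$ in $\varphi$ is
\begin{equation}\label{E:phi}
(D^\alpha u)(x^\sharp)/\alpha!.
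\end{equation}
The series $\varphi$ has a positive radius of convergence at every place. After enlarging $\Sigma$, the coordinates are \'etale on $\mathcal U$ along $x$, and all the numerators in (\ref{E:phi}) are $\Sigma$-integers. All of our geometric data are now fixed.

\subsection{The auxiliary form}

Let $a$ be large, and set $J:=\lfloor a^{1/(2n)}\rfloor\,b$. Take $\nu$ and sections $f_1,\ldots,f_{N_0}$ as in Proposition~\ref{P:small}, so that $N_0\gg a^db^n\nu^{n+d}$. Let $V\subseteq K_v^{N_0}$ be the space of coefficient vectors for which the corresponding combination of the $f_i$ satisfies the condition of Proposition~\ref{P:count}. Its codimension $N_1$ satisfies
\[
N_1/N_0\ll a^{-1}(J/b)^n\leq a^{-1/2}.
\]
The quotient of $\OO_v^{N_0}$ by $(V\cap\OO_v^{N_0})+p^{J\nu}\OO_v^{N_0}$ has $p^{[K_v:\QQ_p]J\nu N_1}$ elements. By the pigeonhole principle, it receives a non-zero vector of $\ZZ^{N_0}$ with zero image and with entries of absolute value at most $\exp(O(1+J\nu N_1/N_0))$. This bound is $\exp(O(b\nu))$.

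So there is a non-zero section $f\in H^0(\Sbar,L_a^\nu)$ of size $\ll\nu b\log b$ that has the form
\[
f=f'+p^{J\nu}f''.
\]
Here $f'$ and $f''$ are $\OO_v$-linear combinations of the $f_i$, and $\calF_1^{\kappa\nu}\calF^{J\nu}(f')$ vanishes on $Y$.

Expand $f'=\sum_\gamma f'_\gamma(y)z^\gamma$ on $\Delta$. For $|\gamma|\leq J\nu$, the function $f'_\gamma$ vanishes to order at least $\kappa\nu$ along $Y_1$. Let $f_0$ be the sum of these terms. By (\ref{E:inside}), the function $f_0$ vanishes to order at least $\kappa\nu$ along $\mathscr L$. Each remaining term gains a factor $p^{-J\nu}$ on $p\Delta$. Therefore
\begin{equation}\label{E:small}
\sup_{p\Delta}|f-f_0|_v\leq p^{-J\nu}\exp(O(\nu b\log b)).
\end{equation}

\subsection{The product formula}

Expand $f$ at $x$ as
\[
f=\sum_{\alpha,\beta}f_{\alpha,\beta}\,t^\alpha(u-\varphi(t))^\beta,\qquad f_{\alpha,\beta}\in K,
\]
and give the pair $(\alpha,\beta)$ the weight $|\alpha|+b|\beta|$.

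\begin{lemma}\label{L:vanish}
If $a$ is sufficiently large, then $f_{\alpha,\beta}=0$ for all $(\alpha,\beta)$ of weight less than $\kappa b\nu$.
\end{lemma}
\begin{proof}
Suppose not, and take a non-zero coefficient $\xi=f_{\alpha,\beta}$ of least weight. We have $|\alpha|<\kappa b\nu$ and $|\beta|<\kappa\nu$. We estimate $\xi$ at each place $w$ of $K$, using absolute values that extend the usual ones on $\QQ$.

For $w\in\Sigma$, the functions $(t,u-\varphi(t))$ are analytic coordinates on a fixed neighborhood of $x$ in $U_w$. Cauchy's inequality gives $\log|\xi|_w\leq O(\nu b\log b)$.

At $v$, the function $f_0$ does not contribute to $\xi$, because $|\beta|<\kappa\nu$. So (\ref{E:small}) gives the better bound
\[
\log|\xi|_v\leq-J\nu\log p+O(\nu b\log b).
\]

Now let $w\notin\Sigma$ have residue characteristic $\ell$. Let $\varphi_b$ be the truncation of $\varphi$ to degrees at most $b$. The terms of $\varphi-\varphi_b$ have weight greater than $b$, and $\xi$ has least weight. So $\xi$ is also the coefficient of $t^\alpha(u-\varphi_b(t))^\beta$ in $f$. The series $f$ has $w$-integral coefficients in $(t,u)$. If $\ell>b$, then $\varphi_b$ is $w$-integral by (\ref{E:phi}), and so $|\xi|_w\leq1$. If $\ell\leq b$, then $\varphi_b(\ell^{1/(\ell-1)}t)$ is $w$-integral, and so $\log|\xi|_w\leq|\alpha|\log\ell/(\ell-1)$.

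Since $\sum_{\ell\leq b}\log\ell/(\ell-1)\ll\log b$, the product formula gives $J\ll b\log b$. By (\ref{E:params}), this says that $a^{1/(2n)}\ll\log a$, which is false for large $a$.
\end{proof}

Let $\mathfrak m$ be the maximal ideal of the completed local ring of $S^\sharp$ at $x^\sharp$, and let $\mathfrak p$ be the ideal of the leaf of $\calN\oplus\calF$. Filter this ring by giving $\mathfrak m^i\mathfrak p^j$ the weight $i+bj$. The components of $u-\varphi(t)$ pull back to elements of $\mathfrak p$. So by Lemma~\ref{L:vanish}, the pullback of $f$ has weight at least $\kappa b\nu=(2\delta+2)b\nu$.

A vector field in $\calN\oplus\calF$ preserves $\mathfrak p$, so it lowers the weight by at most $1$. An arbitrary vector field lowers the weight by at most $b$. Hence every element of $\Theta^{\delta\nu}\calN^{b\nu}\calF^{\delta b\nu}(f)$ has weight at least
\[
(2\delta+2)b\nu-\delta b\nu-b\nu-\delta b\nu=b\nu>0,
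\]
and so vanishes at $x^\sharp$. This contradicts Proposition~\ref{P:zero}, and Theorem~\ref{T:trans} is proved.\qed

\section{Proof of Theorem~\ref{T:main} and Corollary~\ref{C:density}}\label{S:end}

Let $X$, $A$ and $v$ be as in Theorem~\ref{T:main}. The hypotheses on $v$ persist under finite extension of $K$, and the conclusions for a larger field imply those for a smaller one. So we may enlarge $K$.

The Mumford--Tate group of $A$ is a central extension of $\SO(T)$ by the scalars, and $H^1(A)$ is a sum of spin representations. For $\ell\neq p$, inertia at $v$ acts trivially on $T_\ell$, and hence acts through $\pm1$ on $H^1(A)$. We may thus assume that $A$ has good reduction at $v$.

Let $q$ be the cardinality of the residue field. Let $\chi_0^{\pm1},\ldots,\chi_h^{\pm1}$, together with $1$ if $d$ is odd, be the eigenvalues of Frobenius on $T_\ell$. Since $v$ is ordinary, we may assume that $\chi_0$ has slope $1$ and that $\chi_1,\ldots,\chi_h$ are $p$-adic units. The squares of the eigenvalues on $H^1(A)$ have the form $q\prod_i\chi_i^{\pm1}$. So $A_v$ is ordinary, and Theorem~\ref{T:trans} applies.

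By the crystalline comparison theorem for $X$ and by \cite{KM}, the operator $\pi$ has the same eigenvalues as Frobenius on $T_\ell$. Since $v$ is generic, the $\chi_i$ are multiplicatively independent. So the eigenvalues of $\pi$ are distinct, and every non-zero power of $\pi$ generates a Zariski dense subgroup of the same maximal torus $\mathbf T\subseteq\SO(T_D)$.

\subsection{The support of the Hodge line}

Write $T_D=\CC_pe_+\oplus T_D^0\oplus\CC_pe_-$ according to slopes, with $\langle e_+,e_-\rangle=1$. For $\xi\in T_D^0$, define $N_\xi\in\so(T_D)$ by
\[
N_\xi(y):=\langle e_-,y\rangle\xi-\langle\xi,y\rangle e_-.
\]
It lowers slopes by $1$. By \S\ref{SS:real}, there is a unique $\xi\in T_D^0$ such that $\omega$ is spanned by
\[
\exp(N_\xi)e_+=e_++\xi-\tfrac12\langle\xi,\xi\rangle e_-.
\]
Let $\xi=\sum_\chi\xi_\chi$ be its decomposition into eigenvectors of $\pi$.

\begin{lemma}\label{L:support}
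\hfill
\begin{enumerate}
\item[(i)] For each eigenvalue $\chi$ of $\pi$ on $T_D^0$, at least one of $\xi_\chi$ and $\xi_{\chi^{-1}}$ is non-zero.
\item[(ii)] For some such $\chi$, possibly $\chi=1$, both are non-zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Lambda$ be the set of eigenvalues of $\pi$ for which $\omega$ has a non-zero component. Suppose that we prescribe values $R(\chi)\in\QQ(i)$ at all the eigenvalues, with $R(\chi^{-1})=\overline{R(\chi)}$. The interpolating polynomial $R$ of least degree has coefficients in a CM field and is fixed by complex conjugation. So its coefficients are totally real.

If (i) fails for $\chi$, take $R$ to be $1$ at $\chi^{\pm1}$ and $0$ at the other eigenvalues. Then $R(\pi)$ is self-adjoint and kills $\omega$.

If $\Lambda$ and $\Lambda^{-1}$ are disjoint, take $R$ to be $i$ on $\Lambda$, $-i$ on $\Lambda^{-1}$, and $0$ elsewhere. Then $R(\pi)$ is skew-adjoint and preserves $\omega$.

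In either case, $R(\pi)$ preserves the Hodge filtration and is not a scalar, contrary to Theorem~\ref{T:trans}. So (i) holds, and there is an eigenvalue in $\Lambda\cap\Lambda^{-1}$. If it has slope $0$, then (ii) holds. Otherwise $\langle\xi,\xi\rangle\neq0$, which also implies (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

Take a tensor in $T_p^{\otimes m}$ that is fixed by $\Gal_L$. Under the comparison isomorphism, it corresponds to a tensor $y\in\Fil^0(T_D^{\otimes m})$ that is fixed by a power of $\pi$. So $y$ is fixed by $\mathbf T$, and in particular it has slope $0$.

The space $\Fil^0$ is the image under $\exp(N_\xi)$ of the part with slopes at least $0$. So $\exp(-N_\xi)y$ has no component of negative slope. Its component of slope $-1$ is $-N_\xi y$, and hence $N_\xi y=0$.

The non-zero $N_{\xi_\chi}$ are root vectors for distinct roots of $\mathbf T$, so each of them kills $y$. A vector of weight zero that is killed by a root vector is killed by the whole corresponding $\mathfrak{sl}_2$.

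Let $\varepsilon_0,\ldots,\varepsilon_h$ be the characters of $\mathbf T$ that correspond to $\chi_0,\ldots,\chi_h$. By Lemma~\ref{L:support}(i), after inverting some of $\chi_1,\ldots,\chi_h$, the stabilizer of $y$ contains the root groups for
\[
\pm(\varepsilon_i-\varepsilon_0),\qquad 1\leq i\leq h.
\]
If $d$ is odd, part (i) with $\chi=1$ also gives the roots $\pm\varepsilon_0$. If $d$ is even, part (ii) gives the roots $\pm(\varepsilon_i+\varepsilon_0)$ for some $i\geq1$. In both cases, every root of $\SO(T_D)$ is obtained from these by applying their reflections repeatedly. So $y$ is fixed by $\SO(T_D)$.

The comparison isomorphism is an isometry by \cite{Bla}, so the original tensor is fixed by $\SO(T)_{\QQ_p}$. Since $\SO(T)$ is the Mumford--Tate group of $T$, this proves (a).

A reductive subgroup of $\GL(T_p)$ is the pointwise stabilizer of the tensors that it fixes \cite[Proposition~3.1]{Del82}. Since $T$ is self-dual, (a) implies (b). Part (c) is the case $m=2$ of (a).

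Finally, $\End(H^1(A(\CC),\QQ))$ is a representation of $\SO(T)$, so it is a direct summand of a sum of tensor powers of $T$. By (a), the endomorphisms of the rational Tate module that commute with $\Gal_L$ are spanned by Hodge classes, that is, by $\End(A_\Qbar)$. We have $\End(A_\Qbar)=\End(A)$, because the monodromy groups of $A$ are connected. The map in (d) is injective with torsion-free cokernel, so it is an isomorphism.\qed

\subsection{Proof of Corollary~\ref{C:density}}

After a finite extension of $K$, the ordinary places have density $1$ by a theorem of Bogomolov and Zarhin \cite{BZ}. We may also assume that $\Gal_K$ acts trivially on the divisor classes of $X_\Qbar$.

By a theorem of Serre, Frobenius generates a maximal torus of the $\ell$-adic monodromy group of $A$ at a set of places of density $1$, cf.~\cite[\S2.5]{Zyw}. This group surjects onto $\SO(T)_{\QQ_\ell}$ by \cite{Tan,And}, so these places are generic. Theorem~\ref{T:main} therefore applies at a set of places of density $1$.

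Each $H^{2i}(X_\Qbar^m,\QQ_p(i))$ is a direct sum of tensor powers of $T_p$. By Theorem~\ref{T:main}(a), a class fixed by $\Gal_{K_v}$ is fixed by $\SO(T)$, and hence by $\Gal_K$. This proves (a).

For $m=2$, only $\QQ_p$, $T_p$ and $T_p^{\otimes2}$ occur. The invariants of $\SO(T)$ are then spanned by products of algebraic classes on the two factors and by the class of the diagonal. This proves (b).\qed

\end{document}
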